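# Exact size exponent of shocks and static avalanches in Brownian and fractional Brownian potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of a pinned elastic interface moves by jumps, called shocks or static avalanches, when its confining parabola is displaced. Their size exponent has been computed to first order in an $\epsilon$ expansion. There it agrees with the conjecture $\tau=2-\gamma/(d+\zeta)$, where $|q|^\gamma$ is the elasticity, $d$ the internal dimension and $\zeta$ the roughness exponent. We prove this relation for random-field disorder and for fractional Brownian potentials of any Hurst index, with local or long-range elasticity, whenever $0<\zeta<1$ and $d+\zeta>\gamma$. No scaling form is assumed. We show that the number of shocks larger than $s$ is $m^2s^{1-\tau}$, up to a sub-power factor, at every size between the lattice scale and the cutoff. For random fields this gives $\tau=7/5$ in $d=3$, $\tau=5/4$ in $d=2$, and $\tau=5/4$ for a contact line. The main tool is a Ward identity which limits the weight of small but spatially extended shocks.

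## I. Introduction

Magnetic domain walls, wetting fronts and cracks respond to a slowly varying force through sudden rearrangements. The sizes $S$ of these events spread over many decades, with a density $P(S)\sim S^{-\tau}$ [1,2]. The standard model is an elastic interface in a random potential. It jumps between metastable states when driven, and between global minima when kept in equilibrium. This article concerns the second kind of jump.

For the driven problem, a scaling argument due to Narayan and Fisher relates $\tau$ to the roughness exponent [3,4]. For an elastic energy $|q|^\gamma$ the relation reads

$$\tau=2-\frac{\gamma}{d+\zeta}.\tag{1}$$

Le Doussal and Wiese computed the distribution of static avalanches to one loop in the functional renormalization group [5]. They found agreement with (1) to first order in $\epsilon=2\gamma-d$, and asked whether it fails at higher order. The relation is supported by simulations [6] and by a droplet argument of Le Doussal, Müller and Wiese [7], which assumes that excitations are compact and obey scaling.

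Rigorous results are available for the roughness. For $\gamma=2$, $d\le3$ and a fractional Brownian potential of index $H$, Dembin, Elboim and Peled proved that the maximal height in a box of side $L$ with zero boundary values is of order $L^{(4-d)/(4-2H)}$ [8]. Otto, Palmieri and Wagner obtained a modulus of continuity for the Brownian case in $d=1$ [9].

To go from roughness to sizes one must know that shocks are not thin. The statistical tilt symmetry (STS) fixes how far a shock spreads [10], but not how much volume it sweeps. Nor does knowledge of the smallest and largest shocks determine the distribution in between, unless a scaling form is postulated. A similar difficulty arises in long-range percolation, where Hutchcroft derives the cluster-volume exponent by showing that mesoscopic clusters are negligible [11].

Our aim is to establish the power law itself, with exponent (1), at all intermediate sizes. To our knowledge this has not been done before. We translate the long-wavelength part of the disorder relative to the rest, which gives a Ward identity. It shows that if small shocks were too frequent, they would be insensitive to the disorder just ahead of them. We then prove that they are sensitive to it.

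The article is organized as follows. Section II defines the model, and Section III the observables and the precise result. Section IV derives the lower bound from STS. Sections V and VI contain the Ward identity and the upper bound, and Section VII combines the two bounds. The regularity estimates are proved in the appendices.

## II. Model

The interface is a real field $u_x$ on the torus $(\mathbb Z/L\mathbb Z)^d$, with energy

$$\mathcal H_w(u)=\tfrac12(u-w)\cdot A(u-w)+\sum_xV_x(u_x),\qquad A=(\mu^2-\Delta)^{\gamma/2}.\tag{2}$$

Here $0<\gamma\le2$, $\Delta$ is the lattice Laplacian, and $w$ is the center of the parabola, whose curvature is $m^2=\mu^\gamma$. We write $g=A^{-1}$, and $|x|$ for the sup-norm distance to the origin. Local elasticity is $\gamma=2$, and $\gamma=1$ is the contact-line kernel of Ref. [5].

The $V_x$ are independent two-sided fractional Brownian motions, with $V_x(0)=0$ and $\mathbb E[V_x(a)-V_x(a')]^2=|a-a'|^{2H}$, $0<H<1$. Random-field disorder is $H=1/2$. We define

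$$\zeta=\frac{2\gamma-d}{4-2H},\qquad\theta=d-\gamma+2\zeta=\frac d2+H\zeta,\tag{3}$$

and assume

$$0<\zeta<1,\qquad d+\zeta>\gamma.\tag{4}$$

For every $H$, this includes $d=2,3$ with $\gamma=2$, and $d=1$ with $\frac12<\gamma\le1$. Note that $\zeta<\gamma$.

We take $\mu\to0$ with $4/\mu\le L\le\mu^{-p}$, for any fixed $p>1$, and put $n=\ln(1/\mu)$. Constants $C,c$ depend only on $d,\gamma,H,p$ and may change from line to line. So may the constant in

$$\mathcal L=\exp(Cn^{9/10}\ln n)=\mu^{-o(1)}.$$

A quantity is *negligible* if it vanishes faster than every power of $\mu$. We use four elementary facts.

(i) *Ordering.* The off-diagonal elements of $A$ are non-positive, so $\mathcal H(u\vee u')+\mathcal H(u\wedge u')\le\mathcal H(u)+\mathcal H(u')$. Hence there are a lowest and a highest minimizer, $u^-(w)$ and $u^+(w)$, and $u^+(w)\le u^-(w')$ for $w<w'$. Adding an upward force raises both.

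(ii) *STS.* The potentials $V_x(a+\psi_x)-V_x(\psi_x)$ have the same law as $V_x(a)$, for any fixed $\psi$.

(iii) *A crude bound.* Let $V_*=1+\max_x\sup_a|V_x(a)|/(1+|a|)$, so that $\mathbb P(V_*>t)\le CL^de^{-ct^2}$. Comparing a minimizer with the flat state gives

$$\max_x|u_x-w|\le\mu^{-C}V_*(1+|w|)^{1/2}.\tag{5}$$

(iv) *Gaussian coordinates.* The Cameron–Martin norm of a deterministic potential $\phi_x(a)$ is given by $\|\phi\|^2=c_H\sum_x\int dk\,|k|^{1+2H}|\hat\phi_x(k)|^2$. One can write $V=\xi\phi/\|\phi\|+V^\perp$, with $\xi$ a standard Gaussian independent of $V^\perp$. We call $\xi$ the coordinate along $\phi$. If a functional $Z(V)$ is $\sigma$-Lipschitz in this norm, then $\mathbb Ee^{t(Z-\mathbb EZ)}\le e^{t^2\sigma^2/2}$ [12].

## III. Observables

### A. Number of shocks

A shock is a value $w_i$ at which $u^+\ne u^-$. Its profile is $S_i^x=u_x^+-u_x^-$ and its size is $S_i=\sum_xS_i^x$. The number of shocks larger than $s$, per site and per unit of $w$, is

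$$N(s)=L^{-d}\,\mathbb E\,\#\{i:\ 0<w_i<1,\ S_i>s\}.$$

**Theorem.** *Assume (4), and let $\tau$ be given by (1). For small $\mu$,*

$$\mathcal L^{-1}\,m^2s^{1-\tau}\le N(s)\le\mathcal L\,m^2s^{1-\tau}\qquad\text{for all }\ 1\le s\le\mathcal L^{-1}\mu^{-(d+\zeta)}.\tag{6}$$

### B. The tagged shock

Let $w(x,a)$ be the value of $w$ at which the interface crosses the point $(x,a)$. Almost surely $V_0(a)/a$ is unbounded below as $a\downarrow0$. Therefore no minimizer has $u_0=0$, for any $w$ and any added linear force. The origin is thus crossed in a shock, with $u_0^-<0<u_0^+$.

We call this the *tagged shock*, and from now on $w$, $u^\pm$, $S^x$ and $S$ refer to it. By (5), $|w|$ and $|u^\pm_x|$ are at most $\mu^{-C}V_*^2$.

Almost every point is swept by a shock, and $w(x,a)-a$ is stationary. So for any stationary field $f(x,a)$ built from the increments of $V$,

$$L^{-d}\,\mathbb E\sum_{0<w_i<1}\sum_x\int_{u_x^-(w_i)}^{u_x^+(w_i)}f(x,a)\,da=\int da\ \mathbb E\big[f(0,0)\,1_{0<w+a<1}\big]=\mathbb Ef(0,0).\tag{7}$$

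In particular $N(s)=\mathbb E[S^{-1}1_{S>s}]$. We also set

$$\Phi(s)=\mathbb P(S\le s),\qquad\kappa=\frac\gamma{d+\zeta}=2-\tau\in(0,1).$$

Thus $\Phi(s)$ is the fraction of the motion which occurs in shocks of size at most $s$.

### C. Roughness

Fix $\beta>0$ with $3\beta<\zeta$ and $\zeta+\beta<\min(1,\gamma)$. The following is proved in Appendix B. Dyadic numbers are $1,2,4,\dots$

**Lemma 1.** *Outside a negligible event, for all $y$ and all dyadic $r\le1/\mu$,*

$$|u_y^\pm-u_0^\pm|\le Cn\,r^\zeta(1+|y|/r)^{\zeta+\beta},\qquad|u_0^\pm-w|\le Cn\,\mu^{-\zeta}.\tag{8}$$

## IV. Sum rule and lower bound

We first derive a version of the STS relation between droplets and shocks of Ref. [10]. Add $-f\cdot u$ to the energy, and let $w(f)$ be the position of the tagged shock. By ordering, $|w(f)-w(f')|\le\max_x|f_x-f'_x|/m^2$. So $w(f)$, and the ground-state energy evaluated at $(w(f),f)$, are differentiable for almost every $f$.

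At such a point, the energies of the two fixed configurations $u^\pm$ touch the ground-state energy from above. They therefore have the same gradient. Their difference is $\text{const}-m^2wS-\sum_yf_yS^y$, whence

$$\frac{\partial w}{\partial f_y}=-\frac{S^y}{m^2S}.$$

The substitution $u\to u+gf$ removes the force. By STS, the law of the profile does not depend on $f$, and $\mathbb Ew(f)=\mathbb Ew(0)-(gf)_0$. We obtain

$$\mathbb E\big[S^y/S\big]=m^2g_y.\tag{9}$$

Let $b_r$ be the normalized bump of radius $r$ defined in Appendix A, with $r$ dyadic. The probability distribution $m^2g$ gives weight at most $\frac12$ to $|y|<r$ when $\mu r\le c$. Multiplying (9) by $(A-m^2)b_r$ and summing over $y$ gives

$$\mathbb E\Big[S^{-1}\sum_yS^y\,(A-m^2)b_r(y)\Big]=m^2\big[b_r(0)-m^2\,b_r\cdot g\big]\ge c\,m^2r^{-d}.$$

The sum over $y$ is at most $Cr^{-d-\gamma}S$, by (A1). Since $(A-m^2)b_r$ has zero total weight, it is also at most $Cnr^{\zeta-\gamma}$, by (A1) and (8), outside a negligible event. Taking $r^{d+\zeta}$ of order $s$, we conclude that

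$$\mathbb E\min(1,s/S)\ge\frac cn\,m^2s^\kappa\qquad\text{for }\ 1\le s\le c\,\mu^{-(d+\zeta)}.\tag{10}$$

## V. Ward identity

### A. A probe ahead of the shock

In this section and the next, $s=\ell^{d+\zeta}$ with $\ell\le1/\mu$ dyadic, and $v=n^2\ell^\zeta$. Let $\chi$ be a smooth non-decreasing step, with $\chi(a)=0$ for $a\le1$ and $\chi(3-a)=1-\chi(a)$. Define the potentials

$$\Psi_{R,h}(u)=\sum_{|y|\le R}\chi(u_y/h),\qquad\|\Psi_{R,h}\|=c_\chi(2R+1)^{d/2}h^{-H}.\tag{11}$$

Let $\xi(x,z)$ be the coordinate along $\Psi_{\ell,v}$ translated by $x$ in space and by $z$ in height. It is a smooth stationary Gaussian field of unit variance. The variable $\xi=\xi(0,0)$ measures the pinning force in a box just above the origin. We set

$$Y_x(a)=\int_{a-3v}^a\xi(x,z)\,dz.$$

The field $Y$ is obtained from $V$ by a convolution which is even in space and odd in height. Its Fourier multiplier is thus $i\varpi(q,k)$, with $\varpi$ real. From (iv) and (11),

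$$|\varpi|\le\varpi_*:=C\ell^{d/2}v^{1-H}.$$

The variances of $Y$ and $Y'$ are at most $9v^2$ and $4$.

The perturbation $V\to V+tY$ translates the slow modes of the disorder in the height direction. It multiplies the spectral density by $|1+it\varpi|^2=1+t^2\varpi^2$, so the law changes only at second order.

More precisely, $V\pm tY$ has the same law as $V+t^2\tilde Y$, up to additive constants of mean zero. Here $\tilde Y$ has multiplier

$$t^{-2}\big(\sqrt{1+t^2\varpi^2}-1\big)\le\tfrac12\varpi_*|\varpi|.$$

Let $e_w(V)$ be the ground-state energy at a fixed position $w$, and define

$$\Gamma_t(w)=2e_w(V)-e_w(V+tY)-e_w(V-tY).$$

By concavity, $\Gamma_t\ge0$. The equality in law gives the Ward identity

$$\mathbb E\,\Gamma_t(w)=2\,\mathbb E\big[e_w(V)-e_w(V+t^2\tilde Y)\big].\tag{12}$$

### B. Consequence for shocks

We first bound the right-hand side of (12), for $0<w<1$ and $t\le1$. If $\tilde u$ is a minimizer in the potential $V+t^2\tilde Y$, the bracket is at most $-t^2\sum_x\tilde Y_x(\tilde u_x)$.

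Both $\tilde Y$ and $\tilde Y'$ are stationary Gaussian fields with standard deviation at most $C\varpi_*v$. A union bound over sites and unit intervals shows that $\max_x\sup_a|\tilde Y_x(a)|/\ln(2+|a|)$ has root mean square at most $C\varpi_*v\sqrt n$. Applying (5) to $\tilde u$, we find

$$\mathbb E\,\Gamma_t(w)\le Ct^2L^d\,\varpi_*v\,n^2\le t^2L^dn^C\ell^\gamma,\tag{13}$$

where we used $\frac d2+(2-H)\zeta=\gamma$.

We now bound the left-hand side from below. For shock $i$, let $\delta Y_i=\sum_x[Y_x(u_x^+)-Y_x(u_x^-)]$. Use $u^+(w_i)$ as a trial state for one sign of $t$, and $u^-(w_i)$ for the other. The one-sided derivatives of $e_w$ at $w_i$ are those of $\mathcal H_w(u^\pm)$. Hence

$$\Gamma_t(w)\ge t|\delta Y_i|-m^2S_i|w-w_i|-o(|w-w_i|).$$

The area of this triangle is $t^2\delta Y_i^2/(m^2S_i)$ to leading order, and any finite number of such triangles become disjoint as $t\to0$. Fatou's lemma, (13) and (7) then give, for the tagged shock,

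$$\mathbb E\big[(\delta Y/S)^2\big]=L^{-d}\,\mathbb E\sum_{0<w_i<1}\frac{\delta Y_i^2}{S_i}\le n^Cm^2\ell^\gamma.\tag{14}$$

The ratio $\delta Y/S$ is the mean of $Y'$ over the region swept by the shock. By (7) again,

$$\mathbb E\big[(\delta Y/S)1_{S\le s}\big]=\mathbb E\big[\big(\xi(0,0)-\xi(0,-3v)\big)1_{S\le s}\big]=2\,\mathbb E[\xi\,1_{S\le s}].$$

In the last step we used the reflection of heights, which preserves $S$ and maps $\xi(0,0)$ to $-\xi(0,-3v)$. The Cauchy–Schwarz inequality yields

$$\mathbb E[\xi\,1_{S\le s}]\le n^C\big[m^2s^\kappa\,\Phi(s)\big]^{1/2}.\tag{15}$$

Thus, if $\Phi(s)\gg m^2s^\kappa$, the conditional mean of $\xi$ on a small shock would be close to zero or negative. We now exclude this.

## VI. Sensitivity of small shocks and upper bound

### A. Marginal shocks

By (8) with $r=\ell$, the condition $S\le s$ forces $S^0\le Cn\ell^\zeta$, and then $u_y^+\le Cn\ell^\zeta$ for $|y|\le\ell$. So $\{S\le s\}$ differs only by a negligible event from

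$$\mathcal T=\{S\le s,\ \Psi_{\ell,v}(u^+)=0,\ u^+_0\le v\}.$$

We use repeatedly the following *persistence* property. If $\Psi(u^+)=0$ for one of the potentials (11), adding a positive multiple of $\Psi$ to $V$ does not change the set of minimizers at $w$. It therefore does not change the tagged shock.

Consequently, at fixed $V^\perp$, the event $\mathcal T$ is a half-line in $\xi$, with some endpoint $T\in[-\infty,\infty]$. With $\varphi$ the standard Gaussian density, $\mathbb E[\xi1_{\mathcal T}]=\mathbb E\varphi(T)$.

Put $\hat\Psi=\Psi_{\ell,v}/\|\Psi_{\ell,v}\|$, and define the marginal event

$$\mathcal M=\{V\in\mathcal T,\ V-\hat\Psi/n\notin\mathcal T\}.$$

On $\mathcal M$ one has $T\le\xi\le T+1/n$. If also $|\xi|\le n$, then $\varphi(\xi)\le C\varphi(T)$. It follows that

$$\mathbb E[\xi\,1_{S\le s}]\ge\mathbb P(\mathcal M)-\text{negligible}.\tag{16}$$

It remains to show that a small shock can be made marginal at a sub-power cost in probability.

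### B. Creating a droplet

We do this by lowering the potential in a larger region, until a droplet covering the probe becomes degenerate with $u^+$. Let

$$K=n^{1/10},\qquad J=\lfloor n^{9/10}\rfloor,\qquad R_j=\ell Q^j\quad(1\le j\le J),$$

where $Q$ is a dyadic number of order $n^{C_*}$. Suppose that $R_J\le1/\mu$. For $R=R_j$, set

$$h=C_1KR^\zeta,\qquad\Psi=\Psi_{R,h},\qquad\lambda_{\max}=C_2h^2R^{-\gamma}.\tag{17}$$

We call the scale $j$ *good* if the following hold.

(a) $\Psi(u^+)=0$.

(b) $\min_u(\mathcal H_w-\lambda_{\max}\Psi)<\mathcal H_w(u^+)$.

(c) For $0\le\lambda\le\lambda_{\max}$, the highest minimizer $u$ of $\mathcal H_w-\lambda\Psi$ has either $\Psi(u)=0$, or $u_y\ge2v$ for all $|y|\le\ell$.

**Lemma 2.** *For suitable constants $C_1,C_2,C_*$, the event that $\mathcal T$ occurs and no scale is good is negligible.*

The proof is in Appendix C.

Fix $j$, and let $\xi'$ be the coordinate along $\Psi$. Let $\mathcal G_j$ be the event that $\mathcal T$ occurs, $j$ is good, and $|\xi'|\le n^{3/5}$. We condition on the complement of $\xi'$, which leaves a line of potentials. Suppose that this line contains some $V\in\mathcal G_j$, and define

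$$\lambda_*=\inf\{\lambda\ge0:\ \min_u(\mathcal H_w-\lambda\Psi)<\mathcal H_w(u^+)\}.$$

By (b), $\lambda_*<\lambda_{\max}$. For $\lambda<\lambda_*$, the potential $V-\lambda\Psi$ has the same tagged shock as $V$. For $\lambda>\lambda_*$ it cannot satisfy both $\mathcal T$ and (a): by persistence it would then have the same tagged shock as $V$, whereas $u^+$ is no longer a minimizer.

So the threshold $T'=\xi'-\lambda_*\|\Psi\|$ depends only on the line. The whole intersection of $\mathcal G_j$ with the line lies in $[T',T'+I]$, where

$$I=CK^2\ge\lambda_{\max}\|\Psi\|.$$

Let $a_\ell=(2\ell+1)^d/\|\Psi_{\ell,v}\|$ be the maximal value of $\hat\Psi$. We claim that

$$V-\lambda\Psi\in\mathcal M\qquad\text{whenever}\qquad0<\lambda_*-\lambda<\frac{a_\ell}{n(2R+1)^d}.\tag{18}$$

Take $\lambda'$ slightly larger than $\lambda_*$, and let $u$ be the highest minimizer of $\mathcal H_w-\lambda'\Psi$. Its energy is below $\mathcal H_w(u^+)$, so $\Psi(u)>0$. By (c), $\hat\Psi(u)=a_\ell$. Therefore

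$$\mathcal H_w(u)-\lambda\Psi(u)-\hat\Psi(u)/n<\mathcal H_w(u^+)+(\lambda'-\lambda)(2R+1)^d-a_\ell/n<\mathcal H_w(u^+).$$

Hence $u^+$ is not a minimizer at $w$ in the potential $V-\lambda\Psi-\hat\Psi/n$. By persistence this potential is not in $\mathcal T$, which proves (18).

In the coordinate $\xi'$, (18) says that $\mathcal M$ contains an interval $(T',T'+I')$, with

$$1\ge I'\ge c\,n^{-1}(\ell/R)^{d/2}(v/h)^H\ge\mathcal L^{-1}.$$

On $[T',T'+I]$ the Gaussian density varies by at most a factor $\exp[I(n^{3/5}+I)]\le\mathcal L$. Comparing the two intervals and averaging over lines gives $\mathbb P(\mathcal G_j)\le\mathcal L\,\mathbb P(\mathcal M)$.

### C. Upper bound

We sum over $j$ and use Lemma 2, (16) and (15):

$$\Phi(s)\le\mathcal L\big[m^2s^\kappa\,\Phi(s)\big]^{1/2}+\text{negligible}.$$

Solving this inequality gives

$$\Phi(s)\le\mathcal L\,m^2s^\kappa.\tag{19}$$

We assumed $R_J\le1/\mu$. In the opposite case $m^2s^\kappa=(\mu\ell)^\gamma\ge\mathcal L^{-1}$, and (19) follows from $\Phi\le1$. By rounding $\ell$ upwards, (19) holds for every $s\ge1$.

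## VII. Results for the avalanche-size distribution

### A. Proof of the theorem

Since $\kappa<1$, Eq. (19) gives

$$N(s)\le\sum_{j\ge0}\frac{\Phi(2^{j+1}s)}{2^js}\le\mathcal L\,m^2s^{\kappa-1}.$$

For the lower bound we apply (10) at a size $s_1>s$:

$$\frac cn\,m^2s_1^\kappa\le\mathbb E\min(1,s_1/S)\le\Phi(s)+s_1N(s).$$

Choose $s_1/s=\mathcal L$, with a constant large enough that (19) makes $\Phi(s)$ at most half of the left-hand side. Then $N(s)\ge cn^{-1}m^2s_1^{\kappa-1}\ge\mathcal L^{-1}m^2s^{\kappa-1}$. As $\kappa-1=1-\tau$, this proves (6). ∎

### B. Range of the power law

The upper end of the range in (6) is the true cutoff. By (8), $S^y\le n^C\mu^{-\zeta}$ for $|y|\le n^2/\mu$. By (9) and the exponential decay of $g$, more distant sites carry half of $S$ only with negligible probability. Thus $S\le n^C\mu^{-(d+\zeta)}$ outside a negligible event.

Because $\tau>1$, Eq. (6) also shows that shocks occur in every window $(s,\mathcal Ls]$ within the range, at the rate $m^2s^{1-\tau}$ up to a factor $\mathcal L$.

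### C. Avalanche exponent $\tau$

For random-field disorder, $\zeta=\epsilon/3$ with $\epsilon=2\gamma-d$, and

$$\tau=2-\frac{3\gamma}{6\gamma-2\epsilon}=\frac32-\frac{\epsilon}{6\gamma}-\frac{\epsilon^2}{18\gamma^2}-\dots\tag{20}$$

For $\gamma=2$, the first two terms are the one-loop result $\frac32-\frac\epsilon{12}$ of Ref. [5]. The cases of physical interest are the following.

| System | $d$ | $\gamma$ | $\zeta$ | $\tau$ to order $\epsilon$ | exact $\tau$ |
|---|---|---|---|---|---|
| Three-dimensional manifold | 3 | 2 | 1/3 | 17/12 | **7/5** |
| Domain wall | 2 | 2 | 2/3 | 4/3 | **5/4** |
| Contact line | 1 | 1 | 1/3 | 4/3 | **5/4** |

For $d=1$ and $\gamma\downarrow\frac12$, the parameter $\epsilon$ tends continuously to zero within the range (4). In this family, (1) therefore holds to all orders in $\epsilon$.

## VIII. Conclusion

We have shown that static avalanches in Brownian and fractional Brownian potentials follow a power law with the Narayan–Fisher exponent, over the whole range of sizes and for both local and long-range elasticity. The conjectured absence of higher-loop corrections to (1) is thus a theorem for these models.

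The factor $\mathcal L$ prevents us from obtaining the amplitude or the cutoff function, and from taking $\mu\to0$ at fixed $s$. We do not treat $\tau\le1$, which includes the locally elastic random-field line. Random-bond disorder, periodic disorder and depinning are not covered either. The sum rule and the Ward identity rely only on symmetries of the disorder, so for the other static classes the main missing input is an analog of Lemmas 1 and 2.

## Appendix A: Kernels

Let $b\ge0$ be smooth, even, maximal at $0$, and supported in the open unit cube. Let $b_r(y)\propto b(y/r)$ have total weight one, so that $b_1$ is the unit mass at $0$. Put $P_r=e^{-r^\gamma A}$. For fixed $0\le\nu<\gamma$ and $r\ge1$,

$$|Ab_r|\le Cr^{-d-\gamma},\qquad\sum_y|Ab_r(y)|(1+|y|/r)^\nu\le Cr^{-\gamma}\qquad(r\le1/\mu),\tag{A1}$$

$$\sum_ye^{-tA}(y)(1+|y|/r)^\nu\le Ce^{-cm^2t}\qquad(t\le r^\gamma),\tag{A2}$$

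$$\sum_y|P_r(y)-P_r(y-y')|(1+|y|/r)^\nu\le C|y'|/r\qquad(|y'|\le r),\tag{A3}$$

$$P_r(y)\ge cr^{-d}\qquad(|y|\le2r,\ r\le1/\mu).\tag{A4}$$

For $\gamma=2$ these are standard random-walk estimates. For $\gamma<2$ we use

$$A=c_\gamma\int_0^\infty\big(1-e^{-\sigma(\mu^2-\Delta)}\big)\frac{d\sigma}{\sigma^{1+\gamma/2}},\qquad e^{-tA}=\mathbb E\,e^{-t^{2/\gamma}\sigma_1(\mu^2-\Delta)},$$

where $\sigma_1$ is a positive stable variable of index $\gamma/2$. All its moments of order less than $\gamma/2$ are finite, including the negative ones.

The weighted sum of $|(1-e^{-\sigma(\mu^2-\Delta)})b_r|$ is at most $C\sigma/r^2$ for $\sigma\le r^2$, and at most $C(\sigma/r^2)^{\nu/2}$ otherwise. Its maximum is at most $Cr^{-d}\min(1,\sigma/r^2)$. This gives (A1).

Equations (A2)–(A4) follow by averaging the random-walk estimates over $\sigma_1$. For the decay in (A2), apply Hölder's inequality between the total weight $e^{-m^2t}$ and a moment of order slightly larger than $\nu$.

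Finally, $m^2g$ is the law of the walk at time $\sigma/\mu^2$, with $\sigma$ a Gamma variable of shape $\gamma/2$. This gives the properties of $g$ used in Sections IV and VII.

## Appendix B: Regularity of minimizers

Comparing shifted surfaces by means of STS and Gaussian concentration is the method of Refs. [8,9,13]. We need a local form of it, which also covers the perturbed energies $\mathcal H_w-\lambda\Psi$.

### 1. A weighted norm

Fix a dyadic $R\le1/\mu$, a level $K\ge1$ and a position $\bar w$. Define $h,\Psi,\lambda_{\max}$ by (17). Set

$$\Omega(x,r)=\Big[\frac{(R+|x|+r)^2}{Rr}\Big]^\beta,\qquad\omega(x,r)=r^\zeta\,\Omega(x,r),$$

$$[u]=\max_{x\ne y}\frac{|u_x-u_y|}{\omega(x,|x-y|)},\qquad\|u\|_R=\max\big([u],\,|u_0|R^{-\zeta}\big).$$

The weight satisfies $\Omega^{1/\beta}\ge\max(R/r,\,r/R,\,|x|/R)$. For $M\ge1$,

$$\omega(x,Mr)\le M^{\zeta+\beta}\omega(x,r),\qquad\omega(x,r/M)\le M^{\beta-\zeta}\omega(x,r),$$
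$$\omega(x+y,r)\le(1+|y|/r)^{2\beta}\omega(x,r).\tag{B1}$$

### 2. Energy tests

Let $\eta_1>0$ be a small constant, and write $F(u)=A(u-w)$. A *test* is specified by the following data.

- A level $X\in\{K,2K,4K,\dots\}$ and a dyadic $r\le1/\mu$.
- A site $x$ in a grid which contains $0$ and approximates every site within $\eta_1r$.
- A height $z\in X\omega(x,r)\mathbb Z$.
- A shift $\psi=\pm\alpha\,b_r(\cdot-x)/b_r(0)$, with $\alpha=\eta_1X\omega(x,r)$. Its energy scale is $U=\alpha^2r^{d-\gamma}$.
- A value $\lambda\in[0,\lambda_{\max}]$ which is a multiple of $U/(2R+1)^d$.

To a test we associate, at $w=\bar w$, the compact set

$$\mathcal A=\{u:\ \|u\|_R\le X,\ |u_x-z|\le X\omega(x,r),\ \psi\cdot F(u)\ge q\}.$$

For the lower sign of $\psi$ we take $q=C_0U$. For the upper sign we take $q=C_0U+C_0\lambda(\alpha/h)\min(r,R)^d$. Tests with empty $\mathcal A$ are discarded.

We add one *special test*, with $\lambda=0$, $X=K$, $r=R$, $x=0$, $z=0$, the lower sign, $\alpha=6h$ and $q=-C_0U$.

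With $\bar{\mathcal H}=\mathcal H_{\bar w}-\lambda\Psi$, define

$$Z=\min_{u\in\mathcal A}\Big\{\bar{\mathcal H}(u)+\sum_y\big[V_y(u_y-\psi_y)-V_y(u_y)\big]\Big\}-\min_{u\in\mathcal A}\bar{\mathcal H}(u).$$

The test is *passed* if $|Z|\le U$.

Condition on the potentials outside the support of $\psi$. By STS, the first minimum has the law of the second once the centered variable $\sum_yV_y(-\psi_y)$ is subtracted. So $Z$ has conditional mean zero.

On the support of $\psi$, all heights which enter $Z$ lie in an interval of length $CX\omega(x,r)$. Any potential $\phi$ satisfies

$$\Big|\sum_y[\phi_y(a_y)-\phi_y(a'_y)]\Big|\le\|\phi\|\Big(\sum_y|a_y-a_y'|^{2H}\Big)^{1/2}.\tag{B2}$$

Hence $Z$ is Lipschitz in the remaining potentials, with constant $Cr^{d/2}(X\omega)^H$. By (3), the ratio of $U$ to this constant is at least $c\eta_1^2(X\Omega)^{2-H}$. Therefore, conditionally,

$$\mathbb P(|Z|>U/2)\le2e^{-c(X\Omega)^2},\tag{B3}$$

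where $c$ depends on $\eta_1$.

For given $X$, the number of tests with weight at most $\Omega$ is at most $C\Omega^C$. Indeed $R/r$, $r/R$ and $|x|/R$ are at most $\Omega^{1/\beta}$, and the numbers of choices of $x$, $z$ and $\lambda$ are polynomial in these ratios. It follows that all tests with $X\Omega\ge n$ are passed outside a negligible event.

### 3. Bound on the elastic force

Assume that all tests are passed. Let $|w-\bar w|\le L^{-d-3}$ and $0\le\lambda\le\lambda_{\max}$. Let $u$ minimize $\mathcal H_w-\lambda\Psi$, and let $X$ be the smallest level with $X\ge\|u\|_R$.

Rounding $w$ to $\bar w$, and $\lambda$ down to its grid, changes each energy difference below by at most $2U$. If $u$ belongs to the set $\mathcal A$ of a passed test, there is a $u'\in\mathcal A$ with

$$\bar{\mathcal H}(u'-\psi)\le\bar{\mathcal H}(u)+U-\psi\cdot F(u')+\tfrac12\psi\cdot A\psi+\lambda\big[\Psi(u')-\Psi(u'-\psi)\big].\tag{B4}$$

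By (A1), $\psi\cdot A\psi\le CU$. The last term is non-positive for $\psi\le0$, and at most $C\lambda(\alpha/h)\min(r,R)^d$ for $\psi\ge0$.

For an ordinary test and large $C_0$, (B4) would make $u'-\psi$ lower in energy than $u$. Hence $\psi\cdot F(u)<q$, up to rounding, for both signs. This bounds $b_r*F$ at the grid points.

For $|x-x'|\le\eta_1r$, the difference of $b_r*F$ at the two sites is $\sum_yAb_r(y)(u_{x-y}-u_{x'-y})$. By (A1) and (B1), this is at most $C\eta_1^{\zeta-\beta}X\omega(x,r)r^{-\gamma}$.

We also have $r^{\gamma-d}\min(r,R)^d\le R^{\gamma-\zeta}r^\zeta$, because $\zeta<\gamma<d+\zeta$. Thus, for all $x$ and all dyadic $r\le1/\mu$,

$$-\eta_2X\,\omega(x,r)\le r^\gamma(b_r*F)(x)\le(\eta_2X+\Lambda)\,\omega(x,r),\tag{B5}$$

where $\eta_2=C\eta_1^{\zeta-\beta}$ and $\Lambda=C\lambda R^{\gamma-\zeta}/h$. The constants here do not depend on $\eta_1$. The perturbation enters only the upper bound, since it pushes the interface upwards.

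### 4. Mean-value property and Hölder bound

For any $r\ge1$, define $D_r=(1-P_r)(u-w)$. Let $M$ be large, and let $\rho$ be the largest dyadic number not exceeding $\max\{1,\min(r,1/\mu)/M\}$. Then

$$D_r=(1-P_r)(u-b_\rho*u)+\int_0^{r^\gamma}e^{-tA}(b_\rho*F)\,dt.$$

By (B1),

$$\omega(x+y,\rho)\le(\rho/r)^{\zeta-3\beta}(1+|y|/r)^{2\beta}\omega(x,r).$$

The first term of $D_r$ vanishes if $\rho=1$. Otherwise it is at most $CM^{3\beta-\zeta}X\omega(x,r)$ in absolute value, by (A2). By (A2) and (B5), the second term lies between $-CM^\gamma\eta_2X\omega(x,r)$ and $CM^\gamma(\eta_2X+\Lambda)\omega(x,r)$.

Given $\eta>0$, choose $M$ large and then $\eta_1$ small. We obtain

$$-\eta X\,\omega(x,r)\le D_r(x)\le(\eta X+C_\eta\Lambda)\,\omega(x,r).\tag{B6}$$

For two sites $x\ne x'$, apply this with $r=M_1|x-x'|$. By (A3), $|P_ru(x)-P_ru(x')|\le CX\omega(x,r)/M_1$. Therefore

$$[u]\le CM_1^{\zeta+\beta}\big(\eta X+C_\eta\Lambda+X/M_1\big).$$

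Since $\zeta+\beta<1$, we can fix $M_1$ and then $\eta$ so that the terms in $X$ add up to at most $X/8$. As $X\le\max(K,2\|u\|_R)$, it follows that

$$[u]\le\tfrac12\big(K+|u_0|R^{-\zeta}\big)+C\Lambda.\tag{B7}$$

This holds with the same $C$ for all sufficiently small $\eta_1$.

### 5. Proof of Lemma 1

Take $K=n$ and $\lambda=0$. Consider the tests for all dyadic $R\le1/\mu$ and all $\bar w\in L^{-d-3}\mathbb Z$, with the origin of heights moved to any integer $z_0$.

By (5), outside a negligible event we may restrict to $|\bar w|,|z_0|\le\mu^{-C}$. There are polynomially many choices, so all these tests are passed outside a negligible event.

With $z_0$ nearest to $u_0^\pm$, Eq. (B7) gives $[u^\pm]\le n$ for every $R$. This is the first bound in (8). For $r=1/\mu$,

$$(1-e^{-1})(u_0-w)=D_r(0)+\sum_yP_r(y)(u_y-u_0).$$

The second bound follows from (B6) and (A2), with $R$ of order $1/\mu$. ∎

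## Appendix C: Proof of Lemma 2

Here $K=n^{1/10}$. The constants are fixed in the order $C_0,C_1,C_2,\eta,\eta_1,C_*$.

### 1. A scale which passes all tests is good

Suppose that $\mathcal T$ occurs and that all tests are passed for $R=R_j$, with $\bar w$ the point of $L^{-d-3}\mathbb Z$ nearest to $w$.

*Property (a).* We have $0<u_0^+\le v\le KR^\zeta$ if $C_*$ is large. So (B7) gives $\|u^+\|_R\le K$. Choose $C_1$ such that $\|u\|_R\le K$ implies $|u_y|\le h/2$ for $|y|\le R$. Then (a) holds.

*Property (b).* By (B5), $u^+$ belongs to the set $\mathcal A$ of the special test. Equation (B4) provides $u'\in\mathcal A$ with

$$\mathcal H_w(u'-\psi)\le\mathcal H_w(u^+)+Ch^2R^{d-\gamma}.$$

The shift raises $u'$ by at least $3h$ on $cR^d$ sites of the box $|y|\le R$. So $\Psi(u'-\psi)\ge cR^d$, and (b) holds for large $C_2$. From now on $\Lambda\le CK$.

*Property (c).* Let $u$ be the highest minimizer of $\mathcal H_w-\lambda\Psi$, and suppose $\Psi(u)>0$. By ordering, $u\ge u^+$. We first show that

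$$u_0\ge cKR^\zeta.\tag{C1}$$

We may assume $u_0\le KR^\zeta$. Then (B7) gives $\|u\|_R\le CK$.

There is a site $|y|\le R$ with $u_y>h$, at which $u-u^+\ge h/2$. By the Hölder bounds, $u-u^+\ge h/4$ on at least $cR^d$ sites within distance $R$ of $y$. Since $u-u^+\ge0$ everywhere, (A4) gives $P_R(u-u^+)(0)\ge ch$.

Now use the lower bound of (B6) for $u$, and the upper bound, with $\Lambda=0$, for $u^+$:

$$u_0-u_0^+\ge P_R(u-u^+)(0)-C\eta KR^\zeta\ge ch-C\eta KR^\zeta.$$

These constants do not depend on $\eta$. Taking $\eta$ small proves (C1).

By (B7) and (C1), $[u]\le Cu_0R^{-\zeta}$. For $|y|\le\ell$ this gives

$$u_y\ge u_0\big[1-C(\ell/R)^{\zeta-\beta}\big]\ge u_0/2\ge2v,$$

provided $C_*$ is large. This is (c).

### 2. Some scale passes all tests

Fix $\bar w$. The tests with $X\Omega\ge n$ were treated in Appendix B. At scale $j$ there remain at most $n^C$ tests. They satisfy

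$$X\le n,\qquad U\ge n^{-C}R_j^\theta,$$

and their shifts are supported in $B_j=\{|y|\le2n^{1/\beta}R_j\}$. Define $B_0$ in the same way with $R_0=\ell$.

Let $\mathcal F_j$ be generated by the potentials outside $B_j$, so that $\mathcal F_j\subset\mathcal F_{j-1}$. For a remaining test at scale $j$, put $\tilde Z=\mathbb E[Z\,|\,\mathcal F_{j-1}]$.

On $B_{j-1}$, the heights which enter $Z$ are at most $n^CR_j^\zeta$ in absolute value, because $\|u\|_{R_j}\le X$ on $\mathcal A$. By (B2), $Z$ is Lipschitz in the potentials on $B_{j-1}$, with constant

$$n^C|B_{j-1}|^{1/2}R_j^{H\zeta}\le n^CQ^{-d/2}R_j^\theta.$$

For large $C_*$ this is at most $U/n$. So $|Z-\tilde Z|\le U/2$ for all these tests, outside a negligible event.

Let $\mathcal B_j$ be the event that $|\tilde Z|>U/2$ for some remaining test at scale $j$. It belongs to $\mathcal F_{j-1}$. By Jensen's inequality, the exponential-moment bound behind (B3) also holds for $\tilde Z$, conditionally on $\mathcal F_j$. Hence

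$$\mathbb P(\mathcal B_j\,|\,\mathcal F_j)\le n^Ce^{-cK^2}.$$

Conditioning successively on $\mathcal F_1,\mathcal F_2,\dots$ gives

$$\mathbb P(\mathcal B_1\cap\dots\cap\mathcal B_J)\le\big(n^Ce^{-cK^2}\big)^J\le e^{-cn^{11/10}}.$$

This is negligible, and remains so after summing over the polynomially many values of $\bar w$ allowed by (5). Outside a negligible event, some scale therefore passes all tests at the grid point nearest to the tagged $w$. By the first part, that scale is good on $\mathcal T$. ∎
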